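\documentclass[12pt]{amsart}

\title[]{Divergence of Lindstedt series for almost all actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37J40; Secondary 70F07}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\TT}{{\bf T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}
\maketitle

\section{Introduction}

Let $U\subset\rr^2$ be a connected open set and let $\TT^2=(\rr/2\pi\zz)^2$. Consider a Hamiltonian
\begin{equation}\label{ham}
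H=H_0(I)+\ve H_1(I,\theta)+\ve^2H_2(I,\theta)+\cdots,\qquad
H_1=\sum_{k\in\zz^2}f_k(I)e^{ik\cdot\theta},
\end{equation}
which is real analytic near $U\times\TT^2\times\{0\}$. Put
$$
\omega=\nabla H_0,\qquad \rho_0=\omega_1/\omega_2,\qquad
\pa_*=\pa_{I_1}-\rho_0\pa_{I_2},\qquad \tau=\pa_*\rho_0 .
$$
We assume throughout that $\omega_2$ and the twist $\tau$ have no zeros. A point $I^*$ is {\em Diophantine} if, for some $\gamma,\nu>0$, the number $y=\rho_0(I^*)$ satisfies
\begin{equation}\label{dio}
|k_1y+k_2|\geq\gamma|k|^{-\nu},\qquad k\in\zz^2\setminus\{0\}.
\end{equation}
At such a point the equation
\begin{equation}\label{hj}
H(I+\pa_\theta S,\theta,\ve)=h(I,\ve)
\end{equation}
has a unique solution $S=\ve S_1+\ve^2S_2+\cdots$, $h=H_0+\ve h_1+\cdots$ in formal power series of $(I-I^*,\ve)$, where the coefficients of $S$ are analytic functions of $\theta$ with mean zero. The series $h$ is the {\em normal form} of $H$. Evaluating $\pa_\theta S$, $\pa_IS$, $h$ and $\pa_Ih$ at $I^*$, one gets power series in $\ve$, the {\em Lindstedt series with actions $I^*$}. They describe a formal invariant torus on which the angles $\theta+\pa_IS$ turn with frequencies $\pa_Ih$. We say that they converge if they all define holomorphic functions of $(\theta,\ve)$ near $\TT^2\times\{0\}$. The ratio of the frequencies is the series
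$$
\rho=\pa_{I_1}h/\pa_{I_2}h=\rho_0+\ve\rho_1+\ve^2\rho_2+\cdots,\qquad \rho_1=\pa_*f_0/\omega_2 .
$$

The {\em Poincar\'e set} $\cP$ consists of the points $I\in U$ at which $k\cdot\omega(I)=0$ and $f_k(I)\neq0$ for some $k\neq0$. When $\cP$ is dense, Poincar\'e's argument shows that the series cannot converge uniformly for $I^*$ in an open set~\cite[Chapters V and XIII]{Po}. In~\cite[\S149]{Po} he asked whether they might nevertheless converge for suitably chosen actions, and he separated two cases. In one, the actions are corrected at each order so that the frequencies do not depend on $\ve$. He thought convergence improbable there, but by the work of Kolmogorov~\cite{Ko}, Moser~\cite{Mo} and Eliasson~\cite{El} it holds for all Diophantine frequencies. In the other case the frequencies vary with $\ve$, as they do above. Poincar\'e observed that convergence would then produce tori filled with periodic orbits for arbitrarily small $\ve$, which he did not expect to exist in general.

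This observation does not decide whether the series of a given system converge for most actions, and it says nothing about the scalar series $h$ and $\rho$. To our knowledge these questions have remained open, in particular for the restricted three-body problem. For the Birkhoff normal form, divergence was proved by Gong~\cite{Go} for certain Liouville frequencies and by Krikorian~\cite{Kr} for Diophantine ones; see also P\'erez-Marco~\cite{PM} and Fayad~\cite{Fa}. Those theorems concern generic or specially constructed Hamiltonians, and do not apply to one that is prescribed.

Our main result is the following.

\begin{thm}\label{thm}
Assume that $\cP$ is dense in $U$ and that $\rho_1\not\equiv0$.

{\rm(a)} For almost every $I\in U$, each of the power series $h(I,\ve)$ and $\rho(I,\ve)$ has radius of convergence zero.

{\rm(b)} For all but countably many $E$, the curve $H_0=E$ contains at most countably many Diophantine points at which the Lindstedt series converge.
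\end{thm}

The hypotheses involve only $H_0$ and $H_1$, and they can be verified for the planar circular restricted three-body problem. In rotating heliocentric coordinates, with position $q\in\cc$ and mass ratio $\ve$, that problem has the form \eqref{ham} with
\begin{equation}\label{r3}
H_0=-\frac1{2L^2}-G,\qquad H_1=\frac1{|q|}-\frac1{|q-1|}+\RE q,
\end{equation}
and no further terms. Here $I=(L,G)$ and $\theta=(l,g)$ are the Delaunay variables, $0<|G|<L$. The Kepler ellipse has semi-major axis $a=L^2$ and eccentricity $e=(1-G^2/L^2)^{1/2}$.

\begin{cor}\label{cor}
Conclusions {\rm(a)} and {\rm(b)} hold for \eqref{r3} on the set of all $(L,G)$ whose ellipse does not meet the unit circle. In particular, for almost every such ellipse the expansions in the mass ratio of the energy and of the frequency ratio diverge.
\end{cor}

Thus a Diophantine condition, which gives convergence when the frequencies are fixed, almost never does so when the actions are fixed. Exceptional actions have to be allowed in the theorem. Let $x_0$ be Diophantine, let $f$ be analytic with no vanishing Fourier coefficient, and take
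$$
H=I_2+I_1^2/2+\ve I_1+\ve(I_1-x_0)^2f(\theta).
$$
The hypotheses hold, yet all the series terminate on the line $I_1=x_0$. We do not know whether \eqref{r3} has any exceptional action, and we do not treat more than two degrees of freedom.

An account of Poincar\'e's divergence arguments is given by Chenciner~\cite{Ch}, and Siegel's theorem on the Birkhoff transformation is in~\cite{Si}. Invariant curves with complex frequency were studied by Carminati, Marmi and Sauzin~\cite{CMS}, also with Sorrentino~\cite{CMSS}, and by Fierobe, Kaloshin and Trujillo~\cite{FKT}. Gevrey dependence on the frequency is due to Popov~\cite{Pop}. On the resonant coefficients and the non-integrability of \eqref{r3}, see~\cite[Chapter VI]{Po}, \cite{FZ} and~\cite{Ya}.

To prove the theorem we regard $\ve$ as a function of the actions and of a complex frequency ratio. If its Taylor series converge on a set of positive measure, estimates of harmonic measure bring this function into a quasi-analytic class, and it then extends across the real axis. The extension is impossible because of the terms $f_kf_{-k}/(k\cdot\omega)^2$ in $h_2$. Quadratic terms of this kind were identified by Gong~\cite{Go} as a cause of divergence of Birkhoff normal forms. Potential theory was applied to those normal forms in~\cite{PM} and~\cite{Kr}.

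\section{Proof of the theorem}

The Jacobian of $(\rho_0,H_0)$ is $\omega_2\tau$, so $x=\rho_0$ and $E=H_0$ are local coordinates. Covering $U$ by countably many pieces, we may assume that it is a rectangle in these coordinates. We write $I=I(x,E)$.

Call $E$ {\em good} if $\rho_1(I(x,E))$ is not identically zero in $x$ and the numbers $x$ with $I(x,E)\in\cP$ are dense. All but countably many $E$ are good. For the first condition this follows from analyticity. For the second, note that $\cP$ meets the segment $x=p$ for a dense set of rationals $p$. On each such segment some $f_k$, with $k\neq0$ and $k\cdot\omega=0$, is a non-zero analytic function of $E$, and so has only countably many zeros.

Fix $\gamma,\nu>0$ and a real point $(x^0,E^0)$ such that $x^0$ satisfies \eqref{dio}. The letters $C,c,\kappa$ denote positive constants which may depend on these data. We write $[\,\cdot\,]$ for the mean over $\TT^2$ and $|\cdot|_\sigma$ for the supremum on the strip $|\IM\xi_j|<\sigma$.

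Near $I(x^0,E^0)$ solve $H=E$ in the form $I_2=-K(I_1,\theta;E,\ve)$. With $\theta_2$ as time, the motion on the level $H=E$ has Hamiltonian $K$. At $\ve=0$ we have $K_{I_1}=\rho_0$ and $K_{I_1I_1}=\tau$. Hence the Legendre transform
$$
\Lambda(v,\theta;E,\ve)=vI_1-K,\qquad v=K_{I_1},
$$
is well defined, and it is independent of $\theta$ at $\ve=0$. Choose $r_0,s>0$ so that $\Lambda$ is holomorphic and bounded for
$$
|v-x^0|<4r_0,\quad|\IM\theta_j|<4s,\quad|E-E^0|<r_0,\quad|\ve|<r_0,
$$
and so that $\Lambda_{vv}$ is a non-zero constant times a function within $1/10$ of $1$. Put
$$
\cD=\{y\in\cc\colon|y-x^0|\leq r_0\text{ and \eqref{dio} holds}\}.
$$

For a function $u(\xi)$ on $\TT^2$ let
$$
D=y\pa_{\xi_1}+\pa_{\xi_2},\qquad b=1+\pa_{\xi_1}u,\qquad \cE(u)=D\Lambda_v-\Lambda_{\theta_1},
$$
where $\Lambda$ and its derivatives are evaluated at $(v,\theta)=(y+Du,\xi_1+u,\xi_2)$. If $\cE(u)=0$, then
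\begin{equation}\label{torus}
\theta=(\xi_1+u,\xi_2),\qquad I_1=\Lambda_v,\qquad I_2=\Lambda-(y+Du)\Lambda_v
\end{equation}
is an invariant torus of energy $E$ and frequency ratio $y$. For every $u$ one has
\begin{equation}\label{div}
b\,\cE(u)=D(b\Lambda_v)-\pa_{\xi_1}\Lambda .
\end{equation}

We need the KAM theorem for complex $y$, together with its approximating sequence. The proof uses the Lagrangian iteration of Moser and Salamon--Zehnder~\cite{SZ}. Put $\eta_n=\exp(-(3/2)^n)$.

\begin{lemma}\label{kam}
There are $c,\ve_0>0$ with the following property. Let $d_n=c\,4^{-(\nu+1)n}$ and $\cD_n=\{y\colon\dist(y,\cD)<d_n\}$. There are functions $u_n(\xi;y,E,\ve)$, with $u_0=0$, that vanish at $\ve=0$, are holomorphic for
$$
|\IM\xi_j|<s,\quad y\in\cD_n,\quad|E-E^0|<r_0,\quad|\ve|<\ve_0,
$$
and satisfy
$$
|\cE(u_n)|_s+|u_{n+1}-u_n|_s+|\pa_\xi(u_{n+1}-u_n)|_s\leq\eta_n .
$$
For $y\in\cD$ the limit $u$ solves $\cE(u)=0$. Given $\sigma\in(0,s)$, if $|\ve|$ and $|\tilde u|_\sigma$ are small enough and $\cE(\tilde u)=0$, then $\tilde u=u(\xi_1+t,\xi_2)+t$ for some $t\in\cc$.
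\end{lemma}

\begin{proof}
Let $u$ be small in $C^1$ and put $\alpha=b^2\Lambda_{vv}$, so that $[1/\alpha]$ stays away from zero. The linearization of $\cE$ is
$$
\varphi\mapsto D(\Lambda_{vv}D\varphi)+(D\Lambda_{v\theta_1}-\Lambda_{\theta_1\theta_1})\varphi,
$$
and it sends $b$ to $\pa_{\xi_1}\cE(u)$. Therefore
\begin{equation}\label{newton}
b\,\cE(u+bw)=b\,\cE(u)+D(\alpha Dw)+bw\,\pa_{\xi_1}\cE(u)+Q,
\end{equation}
where $Q$ is of second order in $w$ and its first two derivatives. Let $\Pi$ be the projection on the Fourier modes $0<|k|\leq N$. Suppose that \eqref{dio} holds for these $k$ with $\gamma/2$ in place of $\gamma$. Put
$$
\psi=-D^{-1}\Pi(b\,\cE(u)),\qquad
\chi=\frac1\alpha\Big(\psi-\frac{[\psi/\alpha]}{[1/\alpha]}\Big),\qquad w=D^{-1}\Pi\chi .
$$
Then $[\chi]=0$, and $[b\,\cE(u)]=0$ by \eqref{div}. The first two terms on the right of \eqref{newton} add up to
$$
(1-\Pi)(b\,\cE(u))-D\big(\alpha(1-\Pi)\chi\big).
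$$
Suppose that $|\cE(u)|_\sigma\leq\zeta$. The usual estimates of Fourier series and of derivatives give
$$
|bw|_{\sigma-\delta}+|\pa_\xi(bw)|_{\sigma-\delta}\leq C\delta^{-\kappa}\zeta,\qquad
|\cE(u+bw)|_{\sigma-\delta}\leq C\delta^{-\kappa}\zeta(\zeta+e^{-cN\delta}),
$$
provided that $\delta^{-\kappa}\zeta$ is small.

We iterate this step on the strips $\sigma_n=s(1+2^{-n})$. Take $\zeta_n=\exp(-M(3/2)^n)$, and take $N_n$ to be a constant multiple of $M4^n$, so that the exponential above is at most $\zeta_n$. For large $M$ the new error is at most $C2^{\kappa n}\zeta_n^2\leq\zeta_{n+1}$. The corrections are at most $C2^{\kappa n}\zeta_n$, and their sum is small. The iteration can be started because $\cE(0)=O(\ve)$. The condition on the divisors holds within distance $\gamma N_n^{-\nu-1}/2$ of $\cD$. Each step is holomorphic in the parameters and gives $w=0$ at $\ve=0$. This proves the existence statement.

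For uniqueness, note that $u=O(\ve)$ and that $\tilde u(\xi_1+t,\xi_2)+t$ is again a solution. Choose a small $t$ so that this solution equals $u+bw$ with $[w]=0$. Then \eqref{newton} reads $D(\alpha Dw)=-Q$. Solving as above, without truncation, we get $|w|_{\sigma'-\delta}\leq C\delta^{-\kappa}|w|_{\sigma'}^2$. Iteration with geometrically decreasing $\delta$ gives $w=0$.
\end{proof}

On the torus \eqref{torus} we have
$$
I\cdot d\theta=b\Lambda_v\,d\xi_1+(\Lambda-yb\Lambda_v)\,d\xi_2 .
$$
This form is closed by \eqref{div}. Its periods, divided by $2\pi$, are the actions
$$
J_1=[b\Lambda_v],\qquad J_2=[\Lambda]-yJ_1 .
$$
Let $J^{(n)}(y,E,\ve)$ be given by the same formulas with $u_n$ in place of $u$. These maps are uniformly bounded, and $|J^{(n+1)}-J^{(n)}|\leq C\eta_n$. Since $u_n=O(\ve)$ and its derivatives have mean zero,
\begin{equation}\label{Jexp}
J^{(n)}=I(y,E)+\ve J'(y,E)+O(\ve^2)
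\end{equation}
uniformly in $n$. Here $J'$ is independent of $n$ and holomorphic near $(x^0,E^0)$.

The formal solution of \eqref{hj} is also defined at the complex points $I(y,E)$ with $y\in\cD$. The next lemma relates it to the actual tori.

\begin{lemma}\label{formal}
Let $y^*\in\cD$ and $|E^*-E^0|<r_0$. The Taylor series of $J^{(n)}$ at $(y^*,E^*,0)$ converge termwise to a series $\hat J$. If $h$ and $\rho$ denote the formal series at $I(y^*,E^*)$, then
$$
h(\hat J,\ve)=E,\qquad\rho(\hat J,\ve)=y .
$$
\end{lemma}

\begin{proof}
For every $m$ the sum $\sum_n\eta_nd_{n+1}^{-m}$ is finite. By Cauchy's estimates, the Taylor series of $u_n$ in the parameters converge termwise to a formal solution $\hat u=O(\ve)$ of $\cE(\hat u)=0$. Those of $J^{(n)}$ converge to its actions $\hat J$.

Since $I\cdot d\theta$ is closed, the formal torus \eqref{torus} is a graph $I=\hat J+\pa_\theta\hat S$ with $[\hat S]=0$ and $\hat S=O(\ve)$. On it $H=E$. By \eqref{Jexp} we may use $(\hat J,\ve)$ as variables in place of $(y,E,\ve)$. Uniqueness of the formal solution of \eqref{hj} then gives $h(\hat J,\ve)=E$.

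Next, $\pa_y[\Lambda]=[b\Lambda_v]-[\cE(\hat u)\pa_y\hat u]=\hat J_1$. Hence $\pa_y\hat J_2=-y\,\pa_y\hat J_1$, and the series $\pa_y\hat J_1$ has non-zero constant term. Differentiating $h(\hat J,\ve)=E$ in $y$, we obtain $\rho(\hat J,\ve)=y$.
\end{proof}

Assume now that $E^0$ is good and that $\rho_1\neq0$ at $I(x^0,E^0)$. Write $I(x)=I(x,E^0)$. At $(x^0,E^0)$ we have $\nabla\rho_0\cdot\pa_EI=0$, while $\nabla\rho_0\cdot J'=-\rho_1$ by Lemma~\ref{formal}. So $\pa_EI$ and $J'$ are linearly independent. By \eqref{Jexp}, the implicit function theorem applies to the equation
$$
J^{(n)}(y,E,\ve)=I(x)
$$
with unknowns $(E,\ve)$ near $(E^0,0)$, uniformly in $n$. For some small $r>0$ we get a holomorphic solution when $y\in\cD_n$, $|y-x^0|<2r$ and $x$ lies in the disc $B=\{|x-x^0|<r\}$. Denote its $\ve$-component by $\Phi^{(n)}(y,x)$. Then $|\Phi^{(n)}|\leq C$ and $|\Phi^{(n+1)}-\Phi^{(n)}|\leq C\eta_n$. We may assume that $d_0\leq r$.

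For $y\in\cD\cap B$ and $x\in B$ put
$$
\Phi=\lim_n\Phi^{(n)},\qquad\Phi_m=\lim_n\pa_y^m\Phi^{(n)}/m!,\qquad c_m(x)=\Phi_m(x,x),
$$
the last for $x\in\cD\cap B$. Thus $\Phi(y,x)$ is the value of $\ve$ for which the torus with actions $I(x)$ has frequency ratio $y$. The functions $\Phi_m$ are continuous, holomorphic in $x$, and holomorphic in $y$ in the interior of $\cD$.

Let $\beta=(\nu+1)\log4/\log(3/2)$. With $t=(3/2)^n$ we have $\eta_n^{1/2}4^{(\nu+1)nm}=e^{-t/2}t^{\beta m}\leq(2\beta m)^{\beta m}$. So Cauchy's estimates give
\begin{equation}\label{gev}
|\Phi_m|\leq C^mm^{\beta m},\qquad m\geq1 .
\end{equation}
By Lemma~\ref{formal}, $\sum_{m\geq1}c_m(x)t^m$ is the inverse of the series $\ve\mapsto\rho(I(x),\ve)-x$. In particular
\begin{equation}\label{rho2}
\rho_2(I(x))=-\rho_1(I(x))^3c_2(x),\qquad x\in\cD\cap B .
\end{equation}

Let $\cD'$ be the set of real $x$, with $|x-x^0|<r/4$, that satisfy \eqref{dio} with $2\gamma$ in place of $\gamma$. For real $x$ define the cone
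$$
\Gamma(x)=\{y\colon|\RE y-x|<\IM y\}.
$$
If $y\in\Gamma(x)$ and $p$ is real, then $|y-p|\geq|x-p|/\sqrt2$. Hence, for $x\in\cD'$, the parts in $B$ of $\Gamma(x)$ and of its mirror image lie in the interior of $\cD$.

The density of $\cP$ is used only in the following lemma.

\begin{lemma}\label{pole}
Let $x_*\in\cD'$. No function holomorphic near $(x_*,x_*)\in\cc^2$ agrees with $\Phi$ at all nearby points $(y,x)$ with $y\in\Gamma(x_*)$.
\end{lemma}

\begin{proof}
The first two orders of \eqref{hj} give $h_1=f_0$, then $\pa_\theta S_1=-\sum_{k\neq0}kf_ke^{ik\cdot\theta}/(k\cdot\omega)$, and
$$
h_2=[H_2]+\frac12\sum_{k\neq0}\Big\{\frac{(H_0''k\cdot k)f_kf_{-k}}{(k\cdot\omega)^2}
-\frac{k\cdot\pa_I(f_kf_{-k})}{k\cdot\omega}\Big\}.
$$
Moreover $\rho_2=(\pa_*h_2-\rho_1\pa_{I_2}f_0)/\omega_2$. At $I(x)$ we have $k\cdot\omega=\omega_2(k_1x+k_2)$, and the $f_k$ and their derivatives decay exponentially. So these formulas define a holomorphic function $\rho_2(I(x))$ on the upper half of $B$.

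Let $p\in B$ be rational, let $x=p+it$, and let $t\to0^+$. Each term of the series for $t^3\rho_2$ is bounded by $Ce^{-c|k|}$, and it tends to zero unless $k=k_1(1,-p)$. For such $k$ we have, at $I(p)$,
$$
\pa_*(k\cdot\omega)=k_1\omega_2\tau,\qquad H_0''k\cdot k=k_1^2\omega_2\tau .
$$
By dominated convergence,
\begin{equation}\label{res}
\lim_{t\to0^+}(it)^3\rho_2(I(p+it))=-\frac{\tau^2}{\omega_2^2}\sum_{k\neq0,\ k\cdot\omega=0}|f_k|^2,
\end{equation}
where the right side is evaluated at $I(p)$. This limit is not zero when $I(p)\in\cP$.

Suppose that a function as in the statement exists. By \eqref{rho2}, $\rho_2(I(x))$ agrees near $x_*$ in $\Gamma(x_*)$ with a function holomorphic in a disc about $x_*$. It then does so in the whole upper half of that disc. Thus \eqref{res} vanishes for all rational $p$ near $x_*$, which is impossible since $E^0$ is good.
\end{proof}

The bound \eqref{gev} is too weak for the Taylor series of $\Phi$ at one point to determine $\Phi$. We now show that convergence on a set of positive measure improves it. We shall use Watson's lemma~\cite{Ba}: a holomorphic function that is $O(\exp(-c|t|^{-4}))$ near the vertex $t=0$ of a sector of opening greater than $\pi/4$ vanishes identically.

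\begin{lemma}\label{watson}
Let $X\subset\cD'$ be compact, and suppose that $|c_m|\leq C_0^m$ on $X$ for all $m\geq1$. Put $R=\min\{1/(2C_0),r/4\}$. If $x_0$ is a density point of $X$, then
$$
\Phi(y,x_0)=\sum_{m\geq1}c_m(x_0)(y-x_0)^m,\qquad y\in\Gamma(x_0),\ |y-x_0|<R .
$$
\end{lemma}

\begin{proof}
We first estimate $c_m$ on Privalov's sawtooth region
$$
\Omega=\{z\colon\dist(\RE z,X)<\IM z<r/4\},
$$
whose closure lies in $\cD\cap B$. Let $P_0$ be the Poisson integral, in the upper half-plane, of the characteristic function of $\rr\setminus X$. Put $P(z)=2P_0(z)+4\IM z/r$.

If $\IM z=\dist(\RE z,X)>0$, the open interval with center $\RE z$ and radius $\IM z$ misses $X$, so $P_0(z)\geq1/2$. Thus $P\geq1$ on $\pa\Omega\setminus X$. The hypothesis, \eqref{gev} and the maximum principle give
$$
|c_m(z)|\leq C^mm^{\beta mP(z)},\qquad z\in\Omega .
$$
Since $x_0$ is a density point, $P(z)\to0$ as $z\to x_0$ in $\Gamma(x_0)$.

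Let $w$ lie in the narrower cone $|\RE w-x_0|<\frac12\IM w$, and put $\delta=\IM w$. The disc $|z-w|\leq\delta/4$ is contained in $\Gamma(x_0)$. So for all small $\delta$ we have on this disc
\begin{equation}\label{diag}
|c_m(z)|\leq(Cm^{1/8})^m,\qquad m\geq1 .
\end{equation}

We next pass from the diagonal to the line $x=x_0$. Let $\Phi_{mj}$ be the coefficient of $(y-w)^m(x-w)^j$ in the Taylor series of $\Phi$ at $(w,w)$. Near that point $\Phi(y,x)=\sum c_m(x)(y-x)^m$, and hence
$$
\Phi_{mj}=\sum_{i=0}^j(-1)^i\binom{m+i}{i}\frac{c_{m+i}^{(j-i)}(w)}{(j-i)!}.
$$
For $m\geq1$ and $j\leq m$, \eqref{diag} and Cauchy's estimates give
$$
|\Phi_{mj}|\leq(Cm^{1/4})^m(4/\delta)^j .
$$
For $j>m$ we use instead that $\Phi$ is bounded for $|y-w|<\delta/4$ and $|x-w|<r/4$. This gives
$$
|\Phi_{mj}|\leq C(4/\delta)^m(4/r)^j .
$$
Since $|x_0-w|\leq2\delta$, we obtain
\begin{align*}
|\Phi_m(w,x_0)|&\leq\sum_{j\geq0}|\Phi_{mj}|(2\delta)^j\\
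&\leq(m+1)8^m(Cm^{1/4})^m+C(32/r)^m\leq(C'm^{1/4})^m,
\end{align*}
where $C'$ is independent of $w$ and $m$.

Let $F(y)$ be the difference of the two sides of the asserted identity. In the narrow cone near $x_0$ it satisfies $|F^{(m)}|/m!\leq(Cm^{1/4})^m$. By the continuity of the $\Phi_m$, the function $F$ and all its derivatives tend to zero at $x_0$. Taylor's formula gives $|F(y)|\leq(Cm^{1/4}|y-x_0|)^m$ for all $m$. Choosing the best $m$, we get $|F(y)|\leq C\exp(-c|y-x_0|^{-4})$.

The narrow cone has opening $2\arctan(1/2)>\pi/4$. So $F$ vanishes there by Watson's lemma, and on the stated set by analytic continuation.
\end{proof}

\begin{prop}\label{ratio}
If $E$ is good, the series $\rho(I(x,E),\ve)$ diverges for almost every $x$.
\end{prop}

\begin{proof}
Suppose that it converges on a set of positive measure. Take $\nu=2$. For some $\gamma$, the part of this set on which \eqref{dio} holds with constant $2\gamma$ has positive measure. Let $x^0$ be a density point of that part at which $\rho_1\neq0$, and let $E^0=E$. The inverse of a convergent series converges. Hence there is a set $X$ of positive measure as in Lemma~\ref{watson}.

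Put $t=R/20$. Choose a compact set $X_1$ of positive measure that consists of density points of $X$ and lies in an interval $|x-x_1|\leq t/2$. Let $y_*=x_1+it$. For $x\in X_1$, Lemma~\ref{watson} shows that $\Phi(\cdot,x)$ agrees near $y_*$ with a function that is holomorphic and bounded by $1$ in $|y-y_*|<R/2$. Also, the disc $|y-y_*|<t/4$ lies in $\cD\cap B$. Therefore
\begin{align*}
|\Phi_m(y_*,x)|&\leq(2/R)^m,&&x\in X_1,\\
|\Phi_m(y_*,x)|&\leq C(80/R)^m,&&x\in B .
\end{align*}

The set $X_1$ is not polar. By Kellogg's theorem~\cite{Ra}, it contains a point $x_*$ that is regular for the Dirichlet problem in $B\setminus X_1$. The harmonic measure of $\pa B$ in this domain tends to zero at $x_*$. By the two-constant theorem, there is a complex neighborhood of $x_*$ on which $|\Phi_m(y_*,x)|\leq C(4/R)^m$ for all $m$.

Thus $\sum\Phi_m(y_*,x)(y-y_*)^m$ is holomorphic for $x$ near $x_*$ and $|y-y_*|<R/4$. This disc contains $x_*$. Its intersection with $\Gamma(x_*)$ is convex and contains $y_*$, so the sum equals $\Phi$ there. This contradicts Lemma~\ref{pole}.
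\end{proof}

We can now prove part (a). The coefficients of $h$ and $\rho$ are Borel functions of $I$. By Proposition~\ref{ratio} and Fubini's theorem, $\rho(I,\ve)$ diverges almost everywhere.

Suppose that $h(I,\ve)$ converges on a set of positive measure. Choose $\gamma,\nu$ and $(x^0,E^0)$ suitably. Then there is a set $Z$ of positive measure, close to $I(x^0,E^0)$, on which $\rho_0\in\cD$ and $|h_j|\leq C^j$ for all $j\geq1$. We shall bound $\nabla h_j$ at almost every point of $Z$.

Let $c'$ be a small constant. Suppose that $|\ve|<c'd_n$ and that $I\in\cc^2$ is within $c'd_n$ of $Z$. By \eqref{Jexp} and Cauchy's estimates, the equation $J^{(n)}(y,E,\ve)=I$ has a unique solution $(y,E)$ within $d_n/4$ of $(\rho_0(I),H_0(I))$. Write
$$
E=h^{(n)}(I,\ve)=\sum_jh^{(n)}_j(I)\ve^j .
$$
Then $|h^{(n)}|\leq C$ and $|h^{(n+1)}-h^{(n)}|\leq C\eta_n$. By Lemma~\ref{formal}, the Taylor series of $h^{(n)}$ at each point of $Z\times\{0\}$ tend to $h$. Hence on $Z$
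$$
|h_j-h_j^{(n)}|+|\nabla h_j-\nabla h_j^{(n)}|\leq C\sum_{i\geq n}\eta_i(c'd_{i+1})^{-j-1}.
$$
Let $n$ be the least integer with $(3/2)^n\geq j^2$. For large $j$ the right side is at most $1$, and $c'd_n\geq j^{-\kappa}$ for a fixed $\kappa$. So $|h_j^{(n)}|\leq Cj^{\kappa j}$ within distance $j^{-\kappa}$ of $Z$.

At almost every $I^*\in Z$, the set $Z$ has linear density one in both coordinate directions. Fix such a point and such a direction, and take the segment with center $I^*$ and length $2j^{-3\kappa}$. For large $j$, the function $h_j^{(n)}$ differs on this segment by at most $1$ from its Taylor polynomial $T$ of degree $j$. Thus $|T|\leq C^j+2$ on at least half of the segment. The inequalities of Remez and Markov~\cite{BE} give $|T|\leq8^j(C^j+2)$ on the whole segment, and
$$
|T'(I^*)|\leq j^{2+3\kappa}8^j(C^j+2).
$$
So $\nabla h_j(I^*)$ grows at most geometrically, and $\rho(I^*,\ve)$ converges. This holds on a set of positive measure, a contradiction. Part (a) is proved.

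We turn to part (b). Let $E^0$ be good, and suppose that the Lindstedt series converge at $I(x)$ for uncountably many Diophantine $x$. Choose $\gamma,\nu$ so that uncountably many of them satisfy \eqref{dio} with constant $2\gamma$. Let $x^0$ be a condensation point of these at which $\rho_1\neq0$. We get an uncountable set $Y\subset\cD'$ of points of convergence.

Fix $x\in Y$, and write $h(\ve)$ and $\rho(\ve)$ for the sums of the series at $I(x)$. The graph $I(x)+\pa_\theta S$ is invariant and has energy $h(\ve)$. Differentiating \eqref{hj} in $I$ shows that $\phi=\theta+\pa_IS$ moves on it with constant velocity $\pa_Ih$. Write $\theta=\phi+V(\phi,\ve)$ and put $\xi=\phi+(\rho(\ve),1)V_2$. Then
$$
\theta=(\xi_1+\tilde u,\xi_2),\qquad\tilde u=V_1-\rho(\ve)V_2=O(\ve),
$$
and the orbits are the lines of direction $(\rho(\ve),1)$ in $\xi$. Therefore $\cE(\tilde u)=0$ with $y=\rho(\ve)$ and $E=h(\ve)$.

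If $\ve$ is small and $\rho(\ve)\in\cD$, the uniqueness in Lemma~\ref{kam} gives $J(\rho(\ve),h(\ve),\ve)=I(x)$. That is, $\Phi(\rho(\ve),x)=\ve$. So $\Phi(\cdot,x)$ agrees on $\cD$ near $x$ with the holomorphic inverse $\psi_x$ of $\ve\mapsto\rho(\ve)$. Passing to an uncountable subset of $Y$, we may assume that each $\psi_x$ is holomorphic in $|y-x|<R_1$, with $R_1<r/2$ independent of $x$.

Choose $x_1<x_*<x_2$ in $Y$ so that $\ell=x_2-x_1<R_1/4$ and $Y_1=Y\cap[x_1,x_2]$ is infinite. Let $W$ be the part of $\bigcup_{x\in Y_1}\Gamma(x)$ below height $2\ell$. It is open and connected. For $x\in Y_1$, analytic continuation gives $\Phi(\cdot,x)=\psi_x$ on $W$ and on its mirror image.

These two sets contain the boundary of the rectangle
$$
\Delta=\{x_1<\RE y<x_2,\ |\IM y|<\ell\},
$$
except for the points $x_1$ and $x_2$. Hence
$$
\Phi(y,x)=\frac1{2\pi i}\int_{\pa\Delta}\frac{\Phi(t,x)}{t-y}\,dt,\qquad y\in\Delta\cap W,\ x\in Y_1 .
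$$
Both sides are holomorphic in $x\in B$, so the identity holds for all $x\in B$. The right side is holomorphic on $\Delta\times B$. This contradicts Lemma~\ref{pole} and completes the proof of the theorem.

\section{Proof of the corollary}

The ellipses that do not meet the unit circle form four connected regions. They are distinguished by the sign of $G$ and by whether $a(1+e)<1$ or $a(1-e)>1$. On each region $H$ is analytic, and
$$
\omega=(L^{-3},-1),\qquad\pa_*=\pa_L+L^{-3}\pa_G,\qquad\tau=3L^{-4}.
$$
We have to check that $\pa_*f_0\not\equiv0$ and that $\cP$ is dense.

Since $[1/|q|]=1/a$ and $[\RE q]=0$, we have $f_0=L^{-2}-[1/|q-1|]$. Keep $G/L$ fixed. The expansions below are convergent power series in $a$ or $1/a$, with coefficients analytic in $e$, so they may be differentiated. In the inner regions, as $L\to0$,
$$
f_0=L^{-2}-1+O(L^4),\qquad\pa_*f_0=-2L^{-3}+O(1).
$$
In the outer regions, the mean of $1/|q-1|$ over $g$ is $|q|^{-1}+\frac14|q|^{-3}+O(|q|^{-5})$, and $[|q|^{-3}]=|LG|^{-3}$. Hence, as $L\to\infty$,
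$$
f_0=-\tfrac14|LG|^{-3}+O(L^{-10}),\qquad\pa_*f_0=\tfrac34L^{-4}|G|^{-3}+O(L^{-10}).
$$
So $\pa_*f_0\not\equiv0$ in each region.

Now fix $L\neq1$ such that $L^{-3}=n_1/n_2$ is rational, in lowest terms. Then $a\neq1/2$. In the rotating frame the Kepler orbits with actions $(L,G)$ are the curves $q=Z(t)/w$, with $|w|=1$. In terms of the eccentric anomaly $v$,
$$
Z(t)=a\big(\cos v-e+i(G/L)\sin v\big)e^{-it},\qquad L^{-3}t=v-e\sin v .
$$
These curves have period $2\pi n_2$. The time average of $H_1$ along such a curve is
$$
A(G,w)=\frac1a-M(G,w)+\RE\frac{Z_0}{w},\qquad
M(G,w)=\frac1{2\pi n_2}\int_0^{2\pi n_2}\frac{dt}{|Z(t)-w|},
$$
where $Z_0$ is the mean of $Z$. If $(L,G)\notin\cP$, then $A$ does not depend on $w$. As $A$ is analytic in $G$, it suffices to find, on each interval of analyticity, one $G$ for which $A$ depends on $w$.

Suppose first that $a>1/2$. For either sign of $G$, the eccentricity ranges over $(0,e_*)$, where $e_*=|1-a|/a<1$. At $e=e_*$ the curve $Z$ is smooth and touches the unit circle at finitely many points. Let $w_1$ be one of them, and let $w_2$ be a point of the circle that is not. As $e\to e_*$, Fatou's lemma gives $M(G,w_1)\to\infty$, while $M(G,w_2)$ and $Z_0$ stay bounded. So $A$ depends on $w$ when $e$ is close to $e_*$.

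Suppose next that $a<1/2$. Taking $v$ as the variable of integration, we see that $A$ is analytic on the whole interval $-L<G<L$. Let $r_+=a(1+e)$. As $e$ goes from $0$ to $1$ with $G>0$, the quantity $G-r_+^2$ goes from $a^{1/2}-a^2>0$ to $-4a^2$. Choose $e$ so that $G=r_+^2$.

The angular velocity $G/|Z|^2-1$ of $Z$ then vanishes to second order at the time $t_0$ of an apocenter. Therefore
$$
Z(t_0+t)=Z(t_0)\big(1-\lambda t^2+O(t^3)\big),\qquad\lambda>0 .
$$
The function $M$ extends holomorphically to the annulus $r_+<|w|<1/r_+$ as
$$
M(G,w)=\frac1{2\pi n_2}\int_0^{2\pi n_2}(1-Z/w)^{-1/2}(1-\overline Zw)^{-1/2}\,dt,
$$
with the principal branches.

Let $w=(1+\delta)Z(t_0)$ and let $\delta\to0^+$. At time $t_0+t$ we have $1-Z/w=(\delta+\lambda t^2+O(t^3))/(1+\delta)$. So the part of the integral near $t_0$ is asymptotic to a positive multiple of $\log(1/\delta)$. The $n_1$ apocenters in a period are distinct points of the circle $|w|=r_+$, so the rest of the integral stays bounded. Thus $M$ is unbounded near $Z(t_0)$. It cannot be a linear combination of $1$, $w$ and $1/w$, and hence $A$ depends on $w$.

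In both cases $\cP$ is dense on the segment on which $L$ is fixed. These values of $L$ are dense, so $\cP$ is dense. Theorem~\ref{thm} applies to each of the four regions, and the corollary follows.

\end{document}
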